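\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dive}{div}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\go}[1]{\overset{#1}{\rightsquigarrow}}

\title{Global control of water waves}
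\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the two-dimensional gravity-capillary water waves equations are globally exactly controllable, in any positive time, by a pressure supported in an arbitrary open part of the free surface. The initial and final states may have any size, and the result holds in $H^{s+1/2}\times H^s$ for every $s>5/2$. In every dimension we obtain global approximate controllability of smooth states from any open set.
\end{abstract}

\maketitle

\section{Introduction}

A pressure applied to a small part of the surface of a liquid produces waves that soon occupy the whole surface. Which waves can be obtained in this way? For two-dimensional periodic flows with surface tension, Alazard, Baldi and Han-Kwan \cite{ABH} proved that two states close enough to rest, in a Sobolev norm of large index, can be joined in any given time. We show that this is true of any two states, whatever their size, at the regularity of the standard Cauchy theory.

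The theorem of \cite{ABH} was extended by Zhu \cite{Zhu} to every dimension under the geometric control condition, by Haus and Pasquali \cite{HP} to generic bottoms and to constant vorticity, and by Wan and Yang \cite{WY} to hydroelastic waves. All these results concern small data. Decay of the energy under a localized feedback was obtained by Alazard \cite{Al} for solutions assumed to be regular; see also Ding and Zhao \cite{DZ}. We know of no earlier controllability result, exact or approximate, for arbitrary data. One difficulty is that a large solution might break down before a feedback has damped it. We avoid this by using the nonlinearity itself to act, almost instantly, far from the control region.

\subsection{Main result}
Let $\T^d=(\R/2\pi\Z)^d$, $g>0$ and $b\in(0,\infty]$. The fluid occupies the domain $\{-b<y<\eta(t,x)\}$, $x\in\T^d$, so that two-dimensional flows correspond to $d=1$. The velocity is the gradient of a harmonic function $\phi$, with $\pa_y\phi=0$ at $y=-b$ (and $\nabla_{x,y}\phi\to0$ as $y\to-\infty$ if $b=\infty$). Set $\psi=\phi|_{y=\eta}$ and $G(\eta)\psi=(\pa_y\phi-\nabla\eta\cdot\nabla\phi)|_{y=\eta}$. With surface tension equal to $1$, the Zakharov--Craig--Sulem system reads
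\begin{equation}\label{WW}
\left\{\begin{aligned}
\pa_t\eta&=G(\eta)\psi,\\
\pa_t\psi&=Q(\eta,\psi)+H(\eta)-g\eta+P,
\end{aligned}\right.
\end{equation}
where
\[
Q(\eta,\psi)=\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)}-\frac{|\nabla\psi|^2}{2},
\qquad H(\eta)=\dive\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}.
\]
The control is the real function $P$, denoted $P_{\rm ext}$ in \cite{ABH}. With this sign, $P>0$ is a suction. The mean of $\eta$ is conserved, and we take it to be zero.

Let $\cH^s$ be the space of real pairs $U=(\eta,\psi)\in H^{s+1/2}(\T^d)\times H^s(\T^d)$ with $\int\eta\,dx=0$, and let $\|U\|_s$ be its norm. The set of \emph{states} is
\[
\cO^s=\{U\in\cH^s\,;\ \eta>-b\}.
\]
The set $\cO^\infty$ of smooth states carries the $C^\infty$ topology.

\begin{theo}\label{T1}
Let $d=1$, $s>5/2$, $T>0$, and let $\omega\subset\T$ be open and non-empty. For all $U_{in},U_{final}\in\cO^s$ there exists $P\in C^0([0,T];H^s(\T))$, with $\supp P(t)\subset\omega$ for all $t$, such that \eqref{WW} has a unique solution $U\in C^0([0,T];\cO^s)$ with $U(0)=U_{in}$, and this solution satisfies $U(T)=U_{final}$.

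If the two states are smooth, $P$ can be taken in $C_c^\infty((0,T)\times\omega)$.
\end{theo}

\begin{rema}
$i)$ Theorem 1.1 of \cite{ABH} is the first assertion for $s$ large and for states of norm less than a small constant. We do not use that theorem.

$ii)$ The condition $s>5/2$ is that of the Cauchy theory of Alazard, Burq and Zuily \cite{ABZ}. We do not treat the lower exponents which Strichartz estimates make accessible for the Cauchy problem \cite{Ng}. The proof gives no explicit bound on $P$.
\end{rema}

The global part of the argument works in any dimension and needs no geometric condition.

\begin{theo}\label{T2}
Let $d\ge1$, $T>0$, and let $\omega\subset\T^d$ be open and non-empty. For any $U_{in}\in\cO^\infty$ and any non-empty open set $\cV\subset\cO^\infty$, there exists $P\in C_c^\infty((0,T)\times\omega)$ such that the solution of \eqref{WW} with $U(0)=U_{in}$ exists on $[0,T]$ and $U(T)\in\cV$.
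\end{theo}

Together with the local theorem of Zhu, this gives the following.

\begin{coro}\label{C3}
Let $d\ge2$, $T>0$, and assume that every geodesic of $\T^d$ meets the open set $\omega$. For $s$ large enough, any two smooth states are joined in time $T$ by a solution in $C^0([0,T];\cO^s)$, with a control supported in $\omega$ which is piecewise continuous in time with values in $H^s$.
\end{coro}

For $d\ge2$ we do not settle exact controllability for large data of finite regularity, nor without the condition on geodesics.

\subsection{Strategy of the proof}

\subsubsection*{Step 1: Suction at a distance}
A brief pressure adds to $\psi$ any function $\varphi\in C_c^\infty(\omega)$. Add $\lambda\varphi$, wait for a time $\lambda^{-2}$, and subtract $\lambda\varphi$. As $\lambda\to\infty$, the net effect is to add $Q(\eta,\varphi)$ to $\psi$. Outside $\omega$,
\[
Q(\eta,\varphi)=\frac{(G(\eta)\varphi)^2}{2(1+|\nabla\eta|^2)},
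\]
and by Runge approximation $G(\eta)\varphi$ is essentially arbitrary there. It follows that we can imitate every smooth pressure which is \emph{positive outside} $\omega$.

Using large short controls to create new directions goes back, for fluids, to Agrachev and Sarychev \cite{AS}; see \cite{GHM} for the scaling argument and \cite{Ne} for a recent application to exact controllability. The term $Q(\eta,\varphi)$ plays the role of the symmetric product in the control of mechanical systems \cite{BL}. Runge's theorem was used to control perfect fluids by Glass and Horsin \cite{GH}.

\subsubsection*{Step 2: Approximate controllability}
Any motion of the surface is produced by some pressure, which becomes positive after adding a constant. So any smooth state can be approached, up to a constant added to $\psi$. Suction readily increases this constant. To decrease it we build a pump: short waves inside $\omega$ drive an almost steady current outside $\omega$, which lowers $\psi$ by Bernoulli's law. The current has no stagnation point there, like the potential flows of Coron's return method \cite{Co}.

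\subsubsection*{Step 3: Exact control near rest}
We apply controls of the linearized equation on a sequence of shrinking intervals. The errors decay doubly exponentially, which absorbs both the cost of fast controls and the loss of derivatives. This is a version of the time iteration of Liu, Takahashi and Tucsnak \cite{LTT}; see also \cite{Ma}.

\subsubsection*{Step 4: Regularization}
Step 1 loses derivatives, so a rough state must first be steered to a smooth one. For $d=1$, short capillary waves cross $\omega$ many times in any time interval. They therefore feel a localized control only through its spatial average, up to an error which is smoother by half a derivative. A fixed point argument turns this into a gain of regularity for the nonlinear equation, with data of any size.

\subsection{Outline of the paper}
Section~\ref{S2} recalls the estimates that we quote and derives from them a Cauchy theory with a pressure. Sections~\ref{S3} to~\ref{S6} carry out the four steps, and Section~\ref{S7} assembles them. An appendix contains the paradifferential rules and a linear energy estimate.

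Up to the proof of Corollary~\ref{C3} we may shrink $\omega$, so we assume that it is a small ball, and we set $K=\T^d\setminus\omega$. We fix $\beta\in C_c^\infty(0,1)$ with $\int\beta=1$ and, when $d=1$, a non-zero function $\chi\ge0$ in $C_c^\infty(\omega)$.

\section{The Cauchy problem with a pressure}\label{S2}

Write \eqref{WW} as $\pa_tU=X(U)+(0,P)$. Throughout, $s\ge s_0>2+d/2$, and
\[
\cB^s_M=\{U\in\cH^s\,;\ \|U\|_s\le M,\ \eta+b\ge1/M\}.
\]

\subsection{The Dirichlet--Neumann operator}
We use the following classical facts; see \cite[Chapter 3 and Appendix A]{La} and \cite[\S3]{ABZ2}. On the set $\eta>-b$, the map $\eta\mapsto G(\eta)$ is smooth from $W^{1,\infty}$ to $\cL(H^{1/2},H^{-1/2})$, and from $H^r$ to $\cL(H^r,H^{r-1})$ if $r>1+d/2$. The bounds depend only on the norm of $\eta$ and on a lower bound for $\eta+b$. Hence $X\colon\cO^s\to\cH^{s-3/2}$ is smooth, it is bounded on each $\cB^s_M$, and
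\begin{equation}\label{lip}
\|X(U)-X(U')\|_{-1}\le C\|U-U'\|_{s_0-3/2}\qquad(U,U'\in\cB^{s_0}_M).
\end{equation}
For smooth $\eta$, $G(\eta)$ is a self-adjoint elliptic pseudo-differential operator of order one whose kernel consists of the constants. Its inverse on functions with mean zero is denoted by $G(\eta)^{-1}$. Finally, $G_0=G(0)$ is the Fourier multiplier with symbol $G_0(\xi)=|\xi|\tanh(b|\xi|)$, and near $\eta=0$,
\begin{equation}\label{G1}
G(\eta)\psi=G_0\psi-G_0(\eta G_0\psi)-\dive(\eta\nabla\psi)+O(\eta^2\psi).
\end{equation}

\subsection{Symmetrization}
Set
\[
B=B(\eta)\psi=\frac{G(\eta)\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\qquad V=\nabla\psi-B\nabla\eta.
\]
The symmetrization of \cite{ABZ} involves symbols $q$, $p=p^{(1/2)}+p^{(-1/2)}$ and $\gamma=\gamma^{(3/2)}+\gamma^{(1/2)}$ which depend only on $\eta$; see also \cite[\S2]{ABH} and \cite[\S3]{Zhu}. We need only their structure.
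\begin{itemize}
\item $q$ is a smooth positive function of $\nabla\eta$. The symbols $p^{(1/2)}$ and $\gamma^{(3/2)}$ are smooth positive functions of $\nabla\eta$ and $\xi\ne0$. The symbols $p^{(-1/2)}$ and $\gamma^{(1/2)}$ are linear in $\nabla^2\eta$, with coefficients smooth in $(\nabla\eta,\xi)$. Superscripts indicate the homogeneity in $\xi$.
\item $T_p$, $T_q$ and $T_\gamma$ commute with complex conjugation, and $T_\gamma-T_\gamma^*$ has order $0$.
\item If $d=1$, then $\gamma^{(3/2)}=c|\xi|^{3/2}$ with $c=(1+(\pa_x\eta)^2)^{-3/4}$.
\end{itemize}
For a state $U$ and a real pair $W=(\zeta,\varphi)$, put
\[
S_UW=T_p\zeta+iT_q(\varphi-T_B\zeta),\qquad \Phi(U)=S_UU,\qquad A_U=T_V\cdot\nabla+iT_\gamma.
\]
Let $S'_Uu=(T_{1/p^{(1/2)}}\RE u,\,T_{1/q}\IM u)$. By symbolic calculus, uniformly for $U\in\cB_M^{s_0}$,
\begin{equation}\label{param}
I-S'_US_U\ \text{ gains half a derivative on the scale }\cH^\mu.
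\end{equation}
By interpolation, for every $\mu\ge0$,
\begin{equation}\label{equiv}
C^{-1}\|S_UW\|_{H^\mu}\le\|W\|_\mu\le C\big(\|S_UW\|_{H^\mu}+\|W\|_{-1}\big).
\end{equation}

The map $(U,W)\mapsto S_UW$ is smooth from $\cO^{s_0-3/2}\times\cH^{s_0-3/2}$ to a Sobolev space of negative index. For $U,U'\in\cO^{s_0}$ we can therefore define
\begin{equation}\label{defR}
R(U,U')=(dS_U\cdot X(U))(U-U')+S_U\big(X(U)-X(U')\big)+A_US_U(U-U'),
\end{equation}
and $R(U)=R(U,0)$. Along two solutions with $P=0$, this is $(\pa_t+A_U)S_U(U-U')$.

\begin{theo}[\cite{ABZ,dPN}]\label{known}
Let $s\ge s_0>2+d/2$ and $M>0$. There are $C,T>0$ such that:

$a)$ if $P=0$, every $U_0\in\cB^{s}_M$ gives rise to a solution of \eqref{WW} in $C^0([0,T];\cO^{s})$;

$b)$ $\|R(U)\|_{H^s}\le C\|U\|_s$ for all $U\in\cB^{s_0}_M\cap\cH^s$;

$c)$ $\|R(U,U')\|_{H^{s_0-3/2}}\le C\|U-U'\|_{s_0-3/2}$ for all $U,U'\in\cB_M^{s_0}$.
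\end{theo}

Part $a)$ is Theorem 1.1 of \cite{ABZ}. Part $b)$ is the tame remainder estimate of de Poyferr\'e and Nguyen \cite[\S\S3--4]{dPN}, with their H\"older and Besov norms bounded by $\|U\|_{s_0}$. Part $c)$ is the estimate for the symmetrized difference of two solutions, from the uniqueness proof in \cite[\S6]{ABZ}; see also \cite[\S5]{dPN}. These estimates are stated there along solutions with $P=0$. This amounts to the same thing, since every state is the initial value of such a solution. The two papers are written on $\R^d$. Their proofs are unchanged on $\T^d$, which is the setting in which the reduction is used in \cite{ABH,Zhu}.

\subsection{Well-posedness and stability}
It is useful to be able to switch off the free dynamics. Consider
\begin{equation}\label{sw}
\pa_tU=\theta(t)X(U)+(0,P),
\end{equation}
where $\theta\colon[0,T]\to[0,2]$ is a step function and $P\in L^\infty(0,T;H^s)$. No condition is imposed on the support of $P$ in this section. Suppose that $U$ and $U'$ solve \eqref{sw} with the same $\theta$ and with pressures $P$ and $P'$. Since $B$ is linear in $\psi$, the chain rule gives
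\begin{equation}\label{diff}
(\pa_t+\theta A_U)S_U(U-U')=\theta R(U,U')+iT_q\big(P-P'-T_{B(\eta)P}(\eta-\eta')\big).
\end{equation}
In particular,
\begin{equation}\label{para}
(\pa_t+\theta A_U)\Phi(U)=\theta R(U)+J_UP,\qquad J_UP:=iT_q\big(P-T_{B(\eta)P}\eta\big).
\end{equation}

\begin{prop}\label{CP}
Let $M>0$. The constants below do not depend on $\theta$.

$i)$ If a solution $U\in L^\infty(0,T;\cH^s)$ of \eqref{sw} takes its values in $\cB_M^{s_0}$, and if $T+\|P\|_{L^1H^{s_0}}\le M$, then
\begin{equation}\label{tame}
\sup_t\|U(t)\|_s\le C(s,s_0,M)\big(\|U(0)\|_s+\|P\|_{L^1H^s}\big).
\end{equation}

$ii)$ Two solutions with values in $\cB^{s_0}_M$ and with the same $\theta$, $P$ and $U(0)$ coincide.

$iii)$ There is $\delta=\delta(s,M)>0$ such that, if $U_0\in\cB^s_M$ and $T+\|P\|_{L^1H^s}\le\delta$, then \eqref{sw} has a solution $U\in C^0([0,T];\cH^s)$ with $U(0)=U_0$ and with values in $\cB^s_{1/\delta}$.
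\end{prop}

\begin{proof}
$i)$ We have $\|J_UP\|_{H^s}\le C(\|P\|_{H^s}+\|P\|_{H^{s_0}}\|U\|_s)$. Estimate $\|\Phi(U)\|_{H^s}$ by \eqref{para}, Theorem~\ref{known} and Lemma~\ref{lin}. Estimate $\|U\|_{-1}$ by integrating \eqref{sw} and using \eqref{lip}. Then \eqref{equiv} gives
\[
\|U(t)\|_s\le C\Big(\|U(0)\|_s+\|P\|_{L^1H^s}+\int_0^t(1+\|P\|_{H^{s_0}})\|U\|_s\,dt'\Big),
\]
and Gronwall's lemma applies.

$ii)$ The same argument, with \eqref{diff} in place of \eqref{para}, bounds $\|U-U'\|_{s_0-3/2}$ by a multiple of its own integral.

$iii)$ Take $s_0<s$. As long as a solution stays in $\cB^{s_0}_{2M}$, it is bounded in $\cH^s$ by \eqref{tame}, and $\|U(t)-U_0\|_{s_0-3/2}\le C\delta$ by \eqref{sw}. By interpolation, $\|U(t)-U_0\|_{s_0}$ is small with $\delta$. So for $\delta$ small the solution cannot leave $\cB^{s_0}_{2M}$, and we have an a priori bound in $\cH^s$.

Suppose first that on each interval of a finite subdivision either $\theta=0$ or $P=0$. One then solves the equation by integrating $P$ or by Theorem~\ref{known}, and the a priori bound allows one to reach the time $T$. Next let $\theta=1$. Cut $[0,T]$ into $n$ equal intervals $I$ and set
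\begin{equation}\label{split}
(\theta_n,P_n)=\begin{cases}(2,0)&\text{on the first half of }I,\\[2pt]
\big(0,\frac{2}{|I|}\int_IP\,dt\big)&\text{on the second half of }I.\end{cases}
\end{equation}
Then $\|P_n\|_{L^1H^s}\le\|P\|_{L^1H^s}$, and $(\theta_n,P_n)\to(1,P)$ weakly-$*$ in $L^\infty\times L^\infty H^s$. The corresponding solutions are bounded in $\cH^s$ and uniformly Lipschitz in $\cH^{s-3/2}$. A subsequence converges in $C^0\cH^{s_0}$ to a solution $U\in L^\infty\cH^s$. A general $\theta$ reduces to these cases by rescaling time on each step.

By \eqref{para} and Lemma~\ref{lin}, $\Phi(U)\in C^0H^s$, so that $S'_U\Phi(U)$ is continuous in $\cH^s$. By \eqref{param}, $U-S'_U\Phi(U)$ is bounded in $\cH^{s+1/2}$. It is continuous in $\cH^{s_0}$, hence also in $\cH^s$.
\end{proof}

By $i)$ and $iii)$, a solution can be continued, and keeps the regularity of its data and of $P$, as long as it stays in some $\cB^{s_0}_M$.

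\begin{prop}\label{stab}
Let $U\in C^0([0,T];\cO^s)$ solve \eqref{sw}. Assume that $(\theta_n,P_n)\to(\theta,P)$ weakly-$*$ in $L^\infty\times L^\infty H^s$ and that $U_{n}(0)\to U(0)$ in $\cH^s$. Then, for large $n$, the corresponding solutions $U_n$ exist on $[0,T]$. They are bounded in $C^0\cH^s$ and converge to $U$ in $C^0\cH^{s'}$ for all $s'<s$.
\end{prop}

\begin{proof}
Take $s_0<s$ and $M$ such that $U$ has its values in $\cB_M^{s_0}$. Let $T_n\le T$ be the largest time up to which $U_n$ exists and stays in $\cB^{s_0}_{2M}$. On $[0,T_n]$ the $U_n$ are bounded in $\cH^s$ by \eqref{tame}, and uniformly Lipschitz in $\cH^{s-3/2}$. Extend them by constants after $T_n$. Every subsequence has a further subsequence along which $T_n\to T_*$ and $U_n$ converges in $C^0\cH^{s'}$ for all $s'<s$. The limit solves \eqref{sw} on $[0,T_*]$, so it equals $U$ there. Thus $U_n(T_n)$ is interior to $\cB^{s_0}_{2M}$ for large $n$, which forces $T_n=T$.
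\end{proof}

When the hypotheses hold for every $s$, the convergence holds in $\cO^\infty$.

\section{Suction at a distance}\label{S3}

\begin{defi}
Let $U,U'\in\cO^\infty$ and $T\ge0$. We write $U\go{T}U'$ if, for every $\eps>0$ and every neighborhood $\cV$ of $U'$ in $\cO^\infty$, there are $\tau\in(0,T+\eps]$ and $P\in C_c^\infty((0,\tau)\times\omega)$ such that the solution of \eqref{WW} starting from $U$ exists on $[0,\tau]$ and ends in $\cV$.
\end{defi}

For fixed $U$, the set of pairs $(T,U')$ such that $U\go{T}U'$ is closed. The relation is unchanged if the same constant is added to the two potentials. It is also transitive:
\[
U\go{T}U'\ \text{ and }\ U'\go{T'}U''\quad\Longrightarrow\quad U\go{T+T'}U''.
\]
Indeed, by Proposition~\ref{stab}, a control which sends $U'$ into an open set does the same for a neighborhood of $U'$. We use these properties freely.

\subsection{Two elementary moves}

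\begin{lemm}\label{kick}
For $U\in\cO^\infty$ and $\varphi\in C_c^\infty(\omega)$, one has $U\go{0}U+(0,\varphi)$.
\end{lemm}

\begin{proof}
Use the pressure $\tau^{-1}\beta(t/\tau)\varphi$ on $[0,\tau]$. In the variable $t/\tau$ this gives \eqref{sw} on $[0,1]$, with $\theta=\tau$ and $P=\beta\varphi$. Let $\tau\to0$ and apply Proposition~\ref{stab}.
\end{proof}

\begin{lemm}\label{pulse}
For $U_0=(\eta_0,\psi_0)\in\cO^\infty$ and $\varphi\in C_c^\infty(\omega)$, one has
\[
U_0\go{0}U_0+(0,Q(\eta_0,\varphi)).
\]
\end{lemm}

\begin{proof}
For $\lambda\ge1$, let $U=(\eta,\psi)$ be the solution with $P=0$ and $U(0)=(\eta_0,\psi_0+\lambda\varphi)$. Put $\tilde U=(\eta,\tilde\psi)$ with $\tilde\psi=\psi/\lambda$. Choose $M$ such that $\tilde U(0)\in\cB^{s_0}_M$ for all $\lambda$. Let $T_\lambda\le\lambda^{-2}$ be the largest time up to which $U$ exists and $\tilde U\in\cB^{s_0}_{2M}$. We work on $[0,T_\lambda]$ with an arbitrary $s\ge s_0$. The constants below depend on $s$ but not on $\lambda$.

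The operators $S_U$ and $A_U$ are affine in $\psi$, and the two components of $X$ have degrees one and two in $\psi$. By \eqref{defR}, $\mu\mapsto R(\eta,\mu\tilde\psi)$ is therefore a polynomial of degree at most two. Theorem~\ref{known} bounds its values at $\mu=0,\pm1$, and so
\[
\|R(U)\|_{H^s}\le C\lambda^2\|\tilde U\|_s.
\]
Set $z=\Phi(U)-\Phi(U(0))$. Since $\Phi(U)=\RE\Phi(\tilde U)+i\lambda\IM\Phi(\tilde U)$, we have $\|\Phi(\tilde U)-\Phi(\tilde U(0))\|_{H^s}\le\|z\|_{H^s}$. Then \eqref{equiv} gives
\[
\|\tilde U\|_s\le C(1+\|z\|_{H^s}).
\]
Moreover,
\[
(\pa_t+A_U)z=R(U)-A_U\Phi(U(0)),\qquad z(0)=0.
\]
The last term is $O(\lambda^2)$ in $H^s$, because $V=O(\lambda)$ in $W^{1,\infty}$ and $\Phi(U(0))=O(\lambda)$ in $H^{s+3/2}$. Lemma~\ref{lin} applies with $\Lambda=C\lambda$. As $t\le\lambda^{-2}$, it yields
\[
\|z(t)\|_{H^s}\le C\lambda^2\int_0^t(1+\|z\|_{H^s})\,dt'.
\]
Hence $z$ and $\tilde U$ are bounded in every Sobolev norm, uniformly in $\lambda$. Now
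\[
\pa_t\tilde U=\big(\lambda G(\eta)\tilde\psi,\ \lambda Q(\tilde U)+\lambda^{-1}(H(\eta)-g\eta)\big)=O(\lambda),
\]
so $\tilde U(t)=(\eta_0,\varphi)+O(1/\lambda)$ in every norm. In particular $T_\lambda=\lambda^{-2}$ for large $\lambda$, and
\[
\psi(\lambda^{-2})-\lambda\varphi=\psi_0+\int_0^{\lambda^{-2}}\big(\lambda^2Q(\tilde U)+H(\eta)-g\eta\big)\,dt\longrightarrow\psi_0+Q(\eta_0,\varphi)
\]
in $C^\infty$. By Lemma~\ref{kick}, used twice, $U_0\go{\lambda^{-2}}U(\lambda^{-2})-(0,\lambda\varphi)$. Let $\lambda\to\infty$.
\end{proof}

\subsection{Runge approximation}

\begin{lemm}\label{runge}
Let $\eta>-b$ be smooth, let $\omega_0$ be an open ball, and let $\kappa\in C^\infty(\T^d)$ vanish on $\omega_0$. For every $h\in C^\infty(\T^d)$, the function $\kappa h$ lies in the $C^\infty$ closure of each of the spaces
\[
\{\kappa\,G(\eta)\varphi\,;\ \varphi\in C_c^\infty(\omega_0)\},\qquad
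\{\kappa\phi\,;\ \phi\in C^\infty(\T^d),\ G(\eta)\phi\in C_c^\infty(\omega_0)\}.
\]
\end{lemm}

\begin{proof}
We first observe that a distribution $v$ with $v=G(\eta)v=0$ on $\omega_0$ is zero. Indeed, its harmonic extension is smooth up to the part of the surface above $\omega_0$, and has zero Cauchy data there. Extended by zero across this part, it is still harmonic. So it vanishes identically, by analyticity.

By the Hahn--Banach theorem, it suffices to show that $\kappa\mu=0$ for every distribution $\mu$ which annihilates one of the two spaces. In the first case, $G(\eta)(\kappa\mu)=0$ on $\omega_0$ by self-adjointness, and the observation applies to $v=\kappa\mu$.

In the second case, taking $\phi=1$ shows that $\kappa\mu$ has mean zero, so $\kappa\mu=G(\eta)v$ for some distribution $v$. If $f\in C_c^\infty(\omega_0)$ has mean zero, then $\langle v,f\rangle=\langle\kappa\mu,G(\eta)^{-1}f\rangle=0$. Thus $v$ is constant on $\omega_0$. We subtract this constant and apply the observation again.
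\end{proof}

\subsection{Pressures which are positive outside the control region}

\begin{prop}\label{pos}
If $U\in\cO^\infty$ and $f\in C^\infty(\T^d)$ is positive on $K$, then $U\go{0}U+(0,f)$.
\end{prop}

\begin{proof}
Choose a ball $\omega_0\subset\omega$ and a smooth function $\kappa$ which equals $1$ near $K$, vanishes on $\omega_0$ and is supported in $\{f>0\}$. By Lemma~\ref{runge} there are $\varphi_n\in C_c^\infty(\omega_0)$ such that
\[
\kappa\,G(\eta)\varphi_n\longrightarrow\kappa\sqrt{2f(1+|\nabla\eta|^2)}\quad\text{in }C^\infty.
\]
Put $Q_n=Q(\eta,\varphi_n)$. Since $\kappa\nabla\varphi_n=0$, we have $\kappa^2Q_n\to\kappa^2f$. Use Lemma~\ref{pulse} to add $Q_n$ to $\psi$. Then use Lemma~\ref{kick} to add $(1-\kappa^2)(f-Q_n)$, which belongs to $C_c^\infty(\omega)$. The total is $\kappa^2Q_n+(1-\kappa^2)f$, which tends to $f$.
\end{proof}

\begin{prop}\label{relax}
Let $U$ be a smooth solution of \eqref{WW} on $[0,T]$, with a smooth pressure $P$ which is positive on $[0,T]\times K$ and has arbitrary support. Then $U(0)\go{T}U(T)$.
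\end{prop}

\begin{proof}
Let $U_n$ solve \eqref{sw} with the data \eqref{split} and $U_n(0)=U(0)$. By Proposition~\ref{stab}, $U_n(T)\to U(T)$ in $\cO^\infty$. One passes from $U(0)$ to $U_n(T)$ by $n$ free evolutions of duration $T/n$, each followed by the addition of a function $\int_IP\,dt$ to $\psi$. These functions are positive on $K$, so $U(0)\go{T}U_n(T)$ by Proposition~\ref{pos}.
\end{proof}

\section{Approximate controllability}\label{S4}

\subsection{Control up to a constant}

\begin{lemm}\label{modc}
For $U_0,U_1\in\cO^\infty$ and $T>0$, there is $C\in\R$ such that $U_0\go{T}U_1+(0,C)$.
\end{lemm}

\begin{proof}
Set
\[
\eta(t)=\Big(1-\frac tT\Big)\eta_0+\frac tT\eta_1,\qquad \psi(t)=G(\eta(t))^{-1}\pa_t\eta+C_1+C_2t.
\]
This path of states satisfies the first equation in \eqref{WW}, and we define $P$ by the second one. Choose $C_1$ so that $\psi(0)>\psi_0$, then $C_2$ so that $P>0$, and then $C$ so that $\psi_1+C>\psi(T)$. Apply Proposition~\ref{pos} at both ends and Proposition~\ref{relax} in between.
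\end{proof}

\subsection{A pump}
The next lemma serves only to adjust the constant $C$.

\begin{lemm}\label{pump}
There is a smooth $2\pi$-periodic path $t\mapsto(\eta,\psi)(t)\in\cO^\infty$ such that
\[
\pa_t\eta=G(\eta)\psi\ \text{ on }\R\times\T^d,\qquad \pa_t\psi-Q(\eta,\psi)>0\ \text{ on }\R\times K.
\]
\end{lemm}

\begin{proof}
\emph{The current.} Fix a ball $\omega_0$ whose closure lies in $\omega$. There is a smooth function on $\T^d$ without critical points on $K$: take a Morse function and move its critical points into $\omega$ by a diffeomorphism. By the second part of Lemma~\ref{runge}, there is then a smooth function $\phi_*$ with mean zero such that
\[
\nabla\phi_*\ne0\ \text{ on }K,\qquad G_0\phi_*\in C_c^\infty(\omega_0).
\]
Since $G_0\phi_*$ has mean zero, it equals $\dive Y$ for some $Y\in C_c^\infty(\omega_0;\R^d)$.

Let $(e_j)$ be the canonical basis of $\R^d$, and put $\xi_j=je_j$ and $\xi_{d+j}=-(d+j)e_j$ for $1\le j\le d$. Thus $|\xi_j|=j$ for $1\le j\le 2d$. If $\kappa\in C_c^\infty(\omega_0)$ equals $1$ on $\supp Y$, each component of $Y$ is a difference of squares, $Y_j=(\kappa+Y_j/4)^2-(\kappa-Y_j/4)^2$. So there are real functions $a_j\in C_c^\infty(\omega_0)$ with
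\[
Y=\frac12\sum_{j=1}^{2d}a_j^2\,\xi_j.
\]
For a large integer $N$, set
\[
\varphi(t,x)=\frac1N\sum_{j=1}^{2d}a_j(x)\cos\vartheta_j,\qquad\vartheta_j=N\xi_j\cdot x-jt.
\]

\emph{Expansion in the amplitude.} Let $m(\cdot)$ be the mean in time, and $\pa_t^{-1}$ the periodic primitive with mean zero. We look for
\[
\eta=\sum_{k=1}^4\eps^k\eta_k(t,x),\qquad\psi^\sharp=\eps\varphi(t,x)+\sum_{k=2}^4\eps^k\phi_k(x),
\]
where the $\phi_k$ do not depend on time. By Taylor's formula for $G$,
\[
G(\eta)\psi^\sharp=\eps G_0\varphi+\sum_{k=2}^4\eps^k(G_0\phi_k+r_k)+O(\eps^5).
\]
Here $r_k$ has mean zero in $x$, and is a sum of continuous multilinear expressions in $\varphi$ and in the $\eta_l,\phi_l$ with $l<k$. Define successively
\[
\eta_1=\pa_t^{-1}G_0\varphi,\qquad\phi_k=-G_0^{-1}m(r_k),\qquad\eta_k=\pa_t^{-1}(r_k-m(r_k)),
\]
and then
\[
\psi=\psi^\sharp+G(\eta)^{-1}\big(\pa_t\eta-G(\eta)\psi^\sharp\big).
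\]
The pair $(\eta,\psi)$ is smooth and periodic, and $\pa_t\eta=G(\eta)\psi$.

Any given $C^r_{t,x}$ norm of $\varphi$, $\eta_k$ or $\phi_k$ is bounded by a power of $N$. Hence there is a fixed exponent $L$ such that, for $\eps=N^{-L-1}$ and $N$ large, $\eta$ is small and $\psi-\psi^\sharp=O(\eps^5N^L)$ in $C^1_{t,x}$. As $\varphi$ vanishes near $K$, we obtain, after increasing $L$ if necessary,
\begin{equation}\label{onK}
\begin{aligned}
\pa_t\psi&=o(\eps^4),&\qquad\nabla\psi&=\eps^2\nabla\phi_2+o(\eps^2),\\
\nabla\eta&=o(1),&\pa_t\eta&=\eps G_0\varphi+\eps^2\pa_t\eta_2+o(\eps^2),
\end{aligned}
\end{equation}
uniformly on $\R\times K$ as $N\to\infty$.

\emph{The first two terms.} If $\xi\in\Z^d\setminus\{0\}$ and $A_N$ is bounded in $C^\infty(\T^d)$, Taylor's formula for the symbol gives, for every $r$,
\begin{equation}\label{wkb}
e^{-iN\xi\cdot x}G_0(A_Ne^{iN\xi\cdot x})=\sum_{|\alpha|<r}\frac{(\pa_\xi^\alpha G_0)(N\xi)}{\alpha!}D^\alpha A_N+O(N^{1-r})\quad\text{in }C^\infty.
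\end{equation}
It follows that $G_0\varphi=O(N^{-\infty})$ on $K$. It also follows that $\eta_1=\sum_j\RE(A_{j,N}e^{i\vartheta_j})$, where $A_{j,N}=ia_j+O(1/N)$ in $C^\infty(\T^d)$, and $A_{j,N}=O(N^{-\infty})$ with all its derivatives outside $\overline{\omega_0}$.

By \eqref{G1},
\[
r_2=-G_0(\eta_1\pa_t\eta_1)-\dive(\eta_1\nabla\varphi).
\]
The first term has mean zero in time. In $m(\eta_1\nabla\varphi)$ only the diagonal terms survive, and they converge in $C^\infty$ to $\frac12\sum a_j^2\xi_j=Y$. Hence
\[
\phi_2=G_0^{-1}\dive m(\eta_1\nabla\varphi)\longrightarrow\phi_*\quad\text{in }C^\infty.
\]
On $K$ we have $\pa_t\eta_2=-\frac12G_0\pa_t(\eta_1^2)$. The function $\pa_t(\eta_1^2)$ is a sum of terms with phases $\pm\vartheta_j\pm\vartheta_k$ and non-zero time frequency. Their spatial frequencies are non-zero too, because $|\xi_j|=j$. Their amplitudes are bounded in $C^\infty$ and are $O(N^{-\infty})$ outside $\overline{\omega_0}$. By \eqref{wkb}, $\pa_t\eta_2=O(N^{-\infty})$ on $K$.

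Since $\eps$ is a fixed power of $N$, \eqref{onK} now gives $G(\eta)\psi=\pa_t\eta=o(\eps^2)$ on $K$. Therefore
\[
\eps^{-4}\big(\pa_t\psi-Q(\eta,\psi)\big)\longrightarrow\tfrac12|\nabla\phi_*|^2>0
\]
uniformly on $\R\times K$. It remains to fix $N$ large.
\end{proof}

\begin{prop}\label{all}
For all $U_0,U_1\in\cO^\infty$ and $T>0$, one has $U_0\go{T}U_1$.
\end{prop}

\begin{proof}
Let $(\eta,\psi)$ be given by Lemma~\ref{pump}, with $\pa_t\psi-Q(\eta,\psi)\ge2c_0>0$ on $\R\times K$. Put $\eta_*=\eta(0)$, $\psi_*=\psi(0)$ and $\tau=T/3$. For $\nu\in(2\pi/\tau)\mathbb N$, the path
\[
t\longmapsto\big(\eta(\nu t),\ \nu\psi(\nu t)-c_0\nu^2t\big)
\]
solves \eqref{WW} with a pressure which is at least $c_0\nu^2-O(1)$ on $K$. For large $\nu$, Proposition~\ref{relax} applies to it. With $M>\|\psi_*\|_{L^\infty}$, and using Proposition~\ref{pos} at both ends, we get
\[
(\eta_*,0)\go{0}(\eta_*,\nu\psi_*+\nu M)\go{\tau}(\eta_*,\nu\psi_*+\nu M-c_0\nu^2\tau)\go{0}(\eta_*,2\nu M-c_0\nu^2\tau).
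\]
The last constant tends to $-\infty$ as $\nu\to\infty$, and Proposition~\ref{pos} allows us to add any positive constant to it. So $(\eta_*,C)\go{\tau}(\eta_*,C')$ for all real $C,C'$.

By Lemma~\ref{modc} and invariance under the addition of constants, there are $C,C'$ such that $U_0\go{\tau}(\eta_*,C)$ and $(\eta_*,C')\go{\tau}U_1$. The result follows by transitivity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Only the duration has to be adjusted. By Propositions~\ref{all} and~\ref{stab}, there is a control of duration $\tau_2<T/2$ which sends a neighborhood $\cV_2$ of $0$ into $\cV$. By Proposition~\ref{stab}, there is a neighborhood $\cV_1$ of $0$ whose free evolution stays in $\cV_2$ up to time $T$. Steer $U_{in}$ into $\cV_1$ in a time $\tau_1<T/2$, take $P=0$ until the time $T-\tau_2$, and then apply the first control.
\end{proof}

\section{Exact control near the rest state}\label{S5}

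In this section and the next one, $d=1$.

\subsection{The linearized equation}
We use the moment method of Fattorini and Russell \cite{FR}, keeping track of the cost.

\begin{lemm}\label{mom}
For $\tau\in(0,1]$ and $U_0\in\cH^\infty$, there is $P\in C_c^\infty((0,\tau)\times\omega)$, supported in $(0,\tau)\times\supp\chi$, which steers the solution of $\pa_tU=X'(0)U+(0,P)$ from $U_0$ to $0$ in time $\tau$, and satisfies
\[
\|\pa_t^kP\|_{L^\infty H^s}\le\exp(C_{k,s}\tau^{-6})\,\|U_0\|_{s+3k/2}\qquad(k\in\mathbb N,\ s\ge0).
\]
\end{lemm}

\begin{proof}
Let $\ell(\xi)=\sqrt{(g+\xi^2)G_0(\xi)}$, and put $\ell_{\pm j}=\pm\ell(j)$ for $j\ge0$. Since $\ell'(\xi)\ge c\sqrt\xi$ for $\xi>0$, we have $|\ell_j-\ell_n|\ge c|j-n|^{3/2}$ for all $j,n\in\Z$. Consequently, uniformly in $j$,
\[
F_j(z)=\prod_{n\ne j}\Big(1-\frac{z-\ell_j}{\ell_n-\ell_j}\Big)\quad\text{satisfies}\quad|F_j(z)|\le\exp\big(C|z-\ell_j|^{2/3}\big).
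\]
We may choose $\beta$ in a Gevrey class of order less than $4/3$, so that $\widehat\beta(z)=\int\beta(t)e^{izt}dt$ is $O(\exp(-|z|^{3/4}))$ on $\R$. By the Paley--Wiener theorem there is $h_j\in C_c^\infty(0,\tau)$ with
\[
\int h_j(t)e^{izt}\,dt=F_j(z)\,\widehat\beta\big(\tau(z-\ell_j)\big).
\]
Its support lies in the convex hull of $\tau\supp\beta$, and $\int h_je^{i\ell_nt}dt=\delta_{jn}$. As $Cr^{2/3}-\frac12(\tau r)^{3/4}\le C'\tau^{-6}$ for $r\ge0$, Fourier inversion gives
\[
\|\pa_t^kh_j\|_{L^\infty}\le(1+|j|)^{3k/2}\exp(C_k\tau^{-6}).
\]

Set $u_n=\widehat\psi_n-i\,\ell(n)G_0(n)^{-1}\widehat\eta_n$ for $n\neq0$, and $u_0=\widehat\psi_0\in\R$. The $H^s$ norm of $\sum u_ne^{inx}$ is equivalent to $\|U\|_s$, and the linearized equation becomes $\dot u_n+i\ell_{|n|}u_n=\widehat P_n$. We therefore need $\int_0^\tau e^{i\ell_{|n|}t}\widehat P_n\,dt=-u_n(0)$ for all $n$. Take
\[
P(t,x)=2\chi(x)\RE\sum_{n\in\Z}\alpha_nh_{|n|}(t)e^{inx},\qquad\alpha_0\in\R.
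\]
The conditions read
\[
2\widehat\chi_0\alpha_0=-u_0(0),\qquad\widehat\chi_0\alpha_n+\widehat\chi_{2n}\alpha_{-n}=-u_n(0)\quad(n\ne0).
\]
Since $\chi\ge0$, we have $\sup_{n\ne0}|\widehat\chi_{2n}|<\widehat\chi_0$. These $2\times2$ systems are thus uniformly invertible, and the estimate follows.
\end{proof}

\subsection{Time iteration}

\begin{prop}\label{local}
For every $T>0$ there is a neighborhood of $0$ in $\cO^\infty$, each element of which is steered to $0$ in time $T$ by a control in $C_c^\infty((0,T)\times\omega)$.
\end{prop}

\begin{proof}
Fix $M$ such that $\cB^3_M$ is a neighborhood of $0$, and let $\delta=\delta(3,M)$ be given by Proposition~\ref{CP}. Consider consecutive intervals $I_n$, $n\ge1$, of lengths $\tau n^{-2}$, where $\tau<\min(T,\delta,1)/2$. Their total length is less than $T$. Let $U_n$ be the state at the beginning of $I_n$, and put $e_n=\|U_n\|_3$. On $I_n$, apply to \eqref{WW} the control given by Lemma~\ref{mom} for the datum $U_n$. The constants below may depend on $\tau$.

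There are $C_0,c_0>0$ such that, if
\begin{equation}\label{cond}
e^{C_0n^{12}}e_n\le c_0,
\end{equation}
then the solution exists on $I_n$ and is small in $\cH^3$. By \eqref{tame} it satisfies
\[
\sup_{I_n}\|U\|_s\le e^{C_sn^{12}}\|U_n\|_s\qquad(s\ge3).
\]
Thus $\|U_{n+1}\|_s\le e^{C_sn^{13}}\|U_1\|_s$ as long as \eqref{cond} has held at each step.

The linearized flow is bounded on $\cH^{3/2}$, the linearized solution ends at $0$, and $\|X(U)-X'(0)U\|_{3/2}\le C\|U\|_3^2$. By Duhamel's formula,
\[
\|U_{n+1}\|_{3/2}\le e^{Cn^{12}}e_n^2.
\]
If $\|U_1\|_{15/2}\le1$, interpolation gives
\[
e_{n+1}\le\|U_{n+1}\|_{3/2}^{3/4}\,\|U_{n+1}\|_{15/2}^{1/4}\le e^{C_1n^{13}}e_n^{3/2}.
\]
Choose $L$ so large that, for all $n\ge1$, we have $\frac L6(4/3)^n\ge C_1n^{13}$ and $\exp(C_0n^{12}-L(4/3)^n)\le c_0$. If $e_1\le\exp(-4L/3)$, then by induction \eqref{cond} holds at every step and
\[
e_n\le\exp\big(-L(4/3)^n\big).
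\]
For every $s\ge3$ we deduce that
\[
\|U_n\|_s\le e_n^{1/2}\|U_n\|_{2s-3}^{1/2}\le C\exp\big(C_sn^{13}-\tfrac L2(4/3)^n\big).
\]
So the solution, and the control with all its derivatives, tend to zero as $t$ tends to the end of $\bigcup I_n$. We extend both by zero.
\end{proof}

\section{Regularization by the control}\label{S6}

\subsection{An averaging lemma}
Let $s>5/2$, and let $U\in C^0([0,T];\cO^s)$ solve \eqref{WW} with $P\in L^\infty H^s$. By Sobolev embedding, $c$ and $q$ belong to $L^\infty W^{3/2,\infty}$, their time derivatives are bounded, and $V\in L^\infty W^{1,\infty}$. Let $E(t,t')$ be the propagator of $\pa_t+A_U$, given by Lemma~\ref{lin}. For a function $k(t,x)$, denote its mean with respect to arclength by
\[
\langle k\rangle(t)=\int_\T kc^{-2/3}\,dx\Big/\int_\T c^{-2/3}\,dx.
\]

\begin{lemm}\label{aver}
Let $k\in L^\infty(0,T;W^{3/2,\infty})$ be real, with $\pa_tk$ bounded and $k(0)=k(T)=0$. If $w\in C^0([0,T];H^s)$ solves $(\pa_t+A_U)w=0$, then
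\[
\int_0^TE(T,t)T_k(w-\overline w)\,dt-\Big(\int_0^T\langle k\rangle\,dt\Big)w(T)\in H^{s+1/2}.
\]
\end{lemm}

\begin{proof}
We write $\equiv$ for equality modulo $L^\infty(0,T;H^{s+1/2})$. Define
\[
e=e_0(t,x)\,\xi|\xi|^{-3/2},\qquad e_0=\tfrac23c^{-1/3}\pa_x^{-1}\big((k-\langle k\rangle)c^{-2/3}\big),
\]
where $\pa_x^{-1}$ is the periodic primitive with mean zero. It exists by the definition of $\langle k\rangle$. Then $e\in\Gamma^{-1/2}_{3/2}$ and $\pa_te\in\Gamma_0^{-1/2}$, uniformly in time, and
\[
\pa_\xi\gamma^{(3/2)}\pa_xe-\pa_x\gamma^{(3/2)}\pa_\xi e=\tfrac32c\,\pa_xe_0+\tfrac12(\pa_xc)e_0=k-\langle k\rangle.
\]
By \eqref{comp} with $\rho=3/2$, the operator $i[T_{\gamma^{(3/2)}},T_e]-T_{k-\langle k\rangle}$ has order $-1/2$. So do $[T_{\gamma^{(1/2)}},T_e]$ (take $\rho=1/2$), $[T_V\pa_x,T_e]$ (take $\rho=1$) and $T_{\pa_te}$. Hence
\[
(\pa_t+A_U)T_ew\equiv T_kw-\langle k\rangle w.
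\]

The conjugate function solves $(\pa_t+T_V\pa_x-iT_\gamma)\overline w=0$. With $e'=k/(2i\gamma^{(3/2)})$, a symbol of order $-3/2$, we obtain
\[
(\pa_t+A_U)T_{e'}\overline w\equiv i(T_\gamma T_{e'}+T_{e'}T_\gamma)\overline w\equiv T_k\overline w.
\]
Subtract the two identities, apply $E(T,t)$ and integrate in time. The left-hand side gives zero, since $e$ and $e'$ vanish at $t=0$ and $t=T$. Finally, $E(T,t)w(t)=w(T)$, and $E(T,t)$ is bounded on $H^{s+1/2}$.
\end{proof}

\subsection{Gain of regularity}

\begin{prop}\label{half}
Let $s>5/2$, $U_0\in\cO^s$ and $\eps>0$. There are $T\in(0,\eps]$ and $P\in C^0([0,T];H^s)$, supported in $\supp\chi$ and with $P(0)=P(T)=0$, such that the solution with $U(0)=U_0$ exists on $[0,T]$ and satisfies
\[
U(T)\in\cO^{s+1/2},\qquad\sup_t\|P(t)\|_{H^{s-1}}+\sup_t\|U(t)-U_0\|_{s-3/2}\le\eps.
\]
\end{prop}

\begin{proof}
Take $M$ with $U_0\in\cB^s_M$, let $\delta=\delta(s,M)$ be given by Proposition~\ref{CP}, and let $T\le\delta/2$. Let $\mathcal K$ be the set of real $P\in L^2(0,T;H^s)$ such that, for almost every $t$,
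\[
\supp P(t)\subset\supp\chi,\qquad\|P(t)\|_{H^s}\le\delta/(2T).
\]
This set is convex, and it is compact and metrizable for the weak topology. For $P\in\mathcal K$ the solution $U$ exists on $[0,T]$ and stays in $\cB^s_{1/\delta}$. The constants $C$ below do not depend on $T$, $P$ or $N$.

\emph{Definition of a map.} Put $u_0=\Phi(U_0)$. By \eqref{para},
\begin{equation}\label{duh}
\Phi(U(T))=v+\int_0^TE(T,t)J_UP\,dt,\qquad v:=E(T,0)u_0+\int_0^TE(T,t)R(U)\,dt.
\end{equation}
Let $\Pi_N$ be the projection on the frequencies $|n|\le N$. Define
\[
w(t)=E(t,T)(I-\Pi_N)v,\qquad a(t)=\frac{2\beta(t/T)}{T\langle q\chi\rangle(t)},\qquad\mathcal F(P)=-a\,\chi\IM w.
\]
Note that $\langle q\chi\rangle$ is Lipschitz in time and is bounded below by $1/C$.

\emph{The map $\mathcal F$ preserves $\mathcal K$.} The integral in the definition of $v$ is $O(T)$ in $H^s$, by Theorem~\ref{known}. Also $\|E(T,0)\Pi_{\sqrt N}u_0\|_{H^{s+1}}\le C\sqrt N$. Therefore
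\begin{align*}
\sup_t\|\mathcal F(P)\|_{H^s}&\le\frac CT\Big(T+N^{-1/2}+\|(I-\Pi_{\sqrt N})u_0\|_{H^s}\Big),\\
\sup_t\|\mathcal F(P)\|_{H^{s-1}}&\le\frac{C}{TN}.
\end{align*}
We choose $T$ small and then $N$ large. This ensures that $\mathcal F(\mathcal K)\subset\mathcal K$, that $T\le\eps$, and that $CT+C/(TN)$ is as small as we wish.

\emph{The map $\mathcal F$ is weakly continuous.} Let $P_n\rightharpoonup P$ in $\mathcal K$. By Proposition~\ref{stab}, $U_n\to U$ in $C^0\cH^{s_0}$ for $5/2<s_0<s$. Uniformly in time, we then have $a_n\to a$, $J_{U_n}\to J_U$ in $\cL(H^s,H^{s_0})$, and $A_{U_n}\to A_U$ in $\cL(H^s,H^{s-3/2})$. By Duhamel's formula, $E_n\to E$ uniformly in $\cL(H^s,H^{s-3/2})$. The first identity in \eqref{duh} now shows that $v_n\to v$ in the sense of distributions. As $v_n$ is bounded in $H^s$, it converges weakly in $H^s$. The same follows for $w_n(t)$ at each time, and so $\mathcal F(P_n)\rightharpoonup\mathcal F(P)$.

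\emph{Conclusion.} By the Schauder--Tychonoff theorem, $\mathcal F$ has a fixed point $P$. It belongs to $C^0([0,T];H^s)$ and vanishes near $0$ and $T$. It satisfies the required inequality, because
\[
\|U(t)-U_0\|_{s-3/2}\le CT+T\sup_t\|P\|_{H^{s-1}}.
\]
Since $\eta\in L^\infty H^{s+1/2}$, the term $T_{B(\eta)P}\eta$ belongs to $L^\infty H^{s+1/2}$. Modulo this space,
\[
J_UP\equiv iT_qP\equiv-T_k(w-\overline w),\qquad k=\tfrac12a\,q\chi.
\]
Our choice of $a$ gives $\int_0^T\langle k\rangle\,dt=1$. By \eqref{duh} and Lemma~\ref{aver},
\[
\Phi(U(T))\in v-w(T)+H^{s+1/2}=\Pi_Nv+H^{s+1/2}=H^{s+1/2}.
\]
Then $U(T)\in\cH^{s+1/2}$ by \eqref{param}.
\end{proof}

\begin{coro}\label{smooth}
Let $s>5/2$, $U_0\in\cO^s$ and $T>0$. There are $T_*\le T$ and $P\in C^0([0,T_*];H^s)$, supported in $\supp\chi$ and vanishing at $0$ and $T_*$, such that the solution with $U(0)=U_0$ belongs to $C^0([0,T_*];\cO^s)$ and $U(T_*)\in\cO^\infty$.
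\end{coro}

\begin{proof}
Apply Proposition~\ref{half} successively for $n=0,1,\dots$, with the index $s+n/2$ and the parameter $2^{-n}\eps$. The total duration $T_*$ is at most $2\eps$. On the $n$-th interval, the control is bounded by $2^{-n}\eps$ in $H^{s+n/2-1}$, and the state moves by at most $2^{-n}\eps$ in $\cH^{s+n/2-3/2}$. Thus, as $t\to T_*$, $P(t)$ tends to $0$ and $U(t)$ converges, in every Sobolev norm. The limit is within $2\eps$ of $U_0$ in $\cH^{s-3/2}$. If $\eps$ is small, it therefore satisfies $\eta>-b$, and $T_*\le T$.
\end{proof}

\section{End of the proofs}\label{S7}

System \eqref{WW} is reversible: if $(\eta,\psi,P)(t)$ is a solution, so is $(\eta,-\psi,P)(T-t)$.

\begin{proof}[Proof of Theorem~\ref{T1}]
We first steer $U_{in}$ to $0$ in time $T/2$. Corollary~\ref{smooth} brings it to a smooth state in time at most $T/6$. Theorem~\ref{T2} brings this state, in time $T/6$, into the neighborhood given by Proposition~\ref{local} for the time $T/6$. That proposition brings it to $0$, where it stays with $P=0$.

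Do the same with $(\eta_{final},-\psi_{final})$ and reverse time. This steers $0$ to $U_{final}$ in time $T/2$. Each of these controls vanishes at both ends of its time interval, so their concatenation belongs to $C^0([0,T];H^s)$. The solution is unique by Proposition~\ref{CP}. For smooth states we omit Corollary~\ref{smooth}, and the control then belongs to $C_c^\infty((0,T)\times\omega)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C3}]
We use Theorem 1.1 of \cite{Zhu} and the remark which follows it, on infinite depth. Under the assumption on $\omega$, and for $s$ large, they provide $\eps_0>0$ such that any two states of norm less than $\eps_0$ in $\cH^s$ are joined in time $T/3$ by a control in $C^0H^s$ supported in $\omega$. By Theorem~\ref{T2}, the initial state can be steered into this ball in time $T/3$. By Theorem~\ref{T2} and reversibility, the final state can be reached from a point of this ball in time $T/3$. We concatenate the three controls.
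\end{proof}

\appendix

\section{Paradifferential operators and an energy estimate}

We use the calculus of \cite{Me}; see \cite[Appendix A]{ABH} for the torus. The class $\Gamma^m_\rho$ consists of the symbols $a(x,\xi)$ such that $\|\pa_\xi^\alpha a(\cdot,\xi)\|_{W^{\rho,\infty}}\le C_\alpha|\xi|^{m-|\alpha|}$ for $|\xi|\ge1/2$. The operator $T_a$ includes a cut-off near $\xi=0$. An operator has order $m$ if it maps $H^\mu$ to $H^{\mu-m}$ for every $\mu$.

If $a\in\Gamma^m_0$, then $T_a$ has order $m$. If $a\in\Gamma^m_\rho$ and $a'\in\Gamma_\rho^{m'}$ with $\rho>0$, then
\begin{equation}\label{comp}
T_aT_{a'}-\sum_{|\alpha|<\rho}\frac{1}{i^{|\alpha|}\alpha!}T_{\pa_\xi^\alpha a\,\pa_x^\alpha a'}\quad\text{has order }m+m'-\rho.
\end{equation}
If $a\in\Gamma^m_1$, then $T_a^*-T_{\overline a}$ has order $m-1$. The operator norms are bounded by the corresponding seminorms of the symbols, or by their products. If $\chi$ is a smooth function, $\chi-T_\chi$ is a smoothing operator.

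\begin{lemm}\label{lin}
Let $s_0>2+d/2$ and $\Lambda\ge1$, and let $\theta$ be as in \eqref{sw}. Assume that on $[0,T]$,
\[
\|\eta\|_{H^{s_0+1/2}}\le M,\qquad\|V\|_{W^{1,\infty}}+\|\pa_t\eta\|_{W^{1,\infty}}\le\Lambda.
\]
Then $\pa_t+\theta A_U$ has a strongly continuous propagator $E(t,t')$ on every $H^\mu$, forward and backward in time, and
\[
\|E(t,t')\|_{\cL(H^\mu)}\le Ce^{C\Lambda|t-t'|},\qquad C=C(\mu,s_0,M).
\]
For data in $H^\mu$ and a source in $L^1H^\mu$, Duhamel's formula gives the unique solution in $L^\infty H^\mu$, and this solution is continuous in time.
\end{lemm}

\begin{proof}
We follow the energy method of \cite{ABZ}, keeping track of $\Lambda$. Let $\sigma=(\gamma^{(3/2)})^{2\mu/3}\in\Gamma^\mu_{3/2}$. By ellipticity and interpolation,
\[
\mathcal N(w)^2=\|T_\sigma w\|_{L^2}^2+\|w\|^2_{H^{\mu-3/2}}
\]
is equivalent to $\|w\|_{H^\mu}^2$, with constants independent of $\Lambda$. The Poisson bracket of $\sigma$ and $\gamma^{(3/2)}$ vanishes, and $\gamma^{(1/2)}\in\Gamma^{1/2}_{1/2}$. By \eqref{comp}, $[T_\sigma,T_\gamma]$ therefore has order $\mu$. The operators $[T_\sigma,T_V\cdot\nabla]$ and $T_{\pa_t\sigma}$ have order $\mu$, the operator $A_U+A_U^*$ has order $0$, and $A_U$ has order $3/2$. All their norms are at most $C\Lambda$.

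Hence, if $(\pa_t+\theta A_U)w=f$ with $w$ sufficiently regular,
\[
\Big|\frac{d}{dt}\mathcal N(w)^2\Big|\le C\Lambda\,\mathcal N(w)^2+C\|f\|_{H^\mu}\mathcal N(w).
\]
This gives the estimate, and uniqueness by taking a smaller $\mu$. The same estimate holds for the adjoint equation, since $-A_U^*-A_U$ has order $0$. Existence follows by duality, and continuity in time by approximating the data and the source by smooth functions.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} A. Agrachev and A. Sarychev, \emph{Navier--Stokes equations: controllability by means of low modes forcing}, J. Math. Fluid Mech. 7 (2005), 108--152.

\bibitem{Al} T. Alazard, \emph{Stabilization of the water-wave equations with surface tension}, Ann. PDE 3 (2017); arXiv:1610.07917.

\bibitem{ABH} T. Alazard, P. Baldi and D. Han-Kwan, \emph{Control of water waves}, J. Eur. Math. Soc. 20 (2018), 657--745; arXiv:1501.06366.

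\bibitem{ABZ} T. Alazard, N. Burq and C. Zuily, \emph{On the water-wave equations with surface tension}, Duke Math. J. 158 (2011), 413--499.

\bibitem{ABZ2} T. Alazard, N. Burq and C. Zuily, \emph{On the Cauchy problem for gravity water waves}, Invent. Math. 198 (2014), 71--163.

\bibitem{BL} F. Bullo and A. D. Lewis, \emph{Geometric control of mechanical systems}, Springer, 2005.

\bibitem{Co} J.-M. Coron, \emph{On the controllability of 2-D incompressible perfect fluids}, J. Math. Pures Appl. 75 (1996), 155--188.

\bibitem{DZ} Q. Ding and J.-C. Zhao, \emph{Stabilization of gravity-capillary water waves with constant vorticity}, arXiv:2611.02570.

\bibitem{FR} H. O. Fattorini and D. L. Russell, \emph{Exact controllability theorems for linear parabolic equations in one space dimension}, Arch. Rational Mech. Anal. 43 (1971), 272--292.

\bibitem{GH} O. Glass and T. Horsin, \emph{Approximate Lagrangian controllability for the 2-D Euler equation. Application to the control of the shape of vortex patches}, J. Math. Pures Appl. 93 (2010), 61--90.

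\bibitem{GHM} N. Glatt-Holtz, D. Herzog and J. Mattingly, \emph{Scaling and saturation in infinite-dimensional control problems with applications to stochastic partial differential equations}, Ann. PDE 4 (2018).

\bibitem{HP} E. Haus and S. Pasquali, \emph{Controllability for 2D water waves: effects of bottom topography and constant vorticity}, arXiv:2609.09014.

\bibitem{La} D. Lannes, \emph{The water waves problem: mathematical analysis and asymptotics}, Math. Surveys and Monographs 188, Amer. Math. Soc., 2013.

\bibitem{LTT} Y. Liu, T. Takahashi and M. Tucsnak, \emph{Single input controllability of a simplified fluid-structure interaction model}, ESAIM Control Optim. Calc. Var. 19 (2013), 20--42.

\bibitem{Ma} F. Marbach, \emph{Time-iteration methods for controllability}, arXiv:2602.19272.

\bibitem{Me} G. M\'etivier, \emph{Para-differential calculus and applications to the Cauchy problem for nonlinear systems}, Edizioni della Normale, Pisa, 2008.

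\bibitem{Ne} V. Nersesyan, \emph{Small-time global exact controllability of nonlinear Schr\"odinger equations on the circle with bilinear controls}, arXiv:2611.29575.

\bibitem{Ng} Q.-H. Nguyen, \emph{A sharp Cauchy theory for the 2D gravity-capillary waves}, arXiv:1601.07442.

\bibitem{dPN} T. de Poyferr\'e and Q.-H. Nguyen, \emph{A paradifferential reduction for the gravity-capillary waves system at low regularity and applications}, Bull. Soc. Math. France 145 (2017), 643--710; arXiv:1508.00326.

\bibitem{WY} L. Wan and J. Yang, \emph{Exact controllability of two-dimensional hydroelastic waves}, arXiv:2603.01646.

\bibitem{Zhu} H. Zhu, \emph{Control of three dimensional water waves}, Arch. Ration. Mech. Anal. 236 (2020), 893--966; arXiv:1712.06130.

\end{thebibliography}

\end{document}
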